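\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathfrak M}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\sms}{\setminus}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\qsub}{\overset{q}{\subset}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}\ }

\begin{document}
\title[Uniqueness and classification of large solutions]
{Large solutions of $-\Delta u+u^q=0$ in arbitrary open sets:
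a uniqueness criterion and a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the uniqueness of large
solutions of $-\Delta u+u^q=0$ in an arbitrary open set $\Omega\subset\RN$, for
all $N\ge2$ and $q>1$: up to a set of $C_{2,q'}$ capacity zero, $\RN\sms\Omega$
must be the $C_{2,q'}$-fine closure of the set of points at which it is not thin
for the Laplacian. When the condition fails, the existence of one large solution
implies that of a continuum, and we describe all of them. The proof rests on a
representation theorem for supersolutions. We also extend the capacitary estimate
and the Wiener criterion of Marcus and V\'eron from maximal solutions to all
supersolutions, and the uniqueness criterion to bounded finely open sets.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with non-negative solutions of
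\begin{equation}\label{eq}
 -\Delta u+u^q=0
\end{equation}
in a non-empty open set $\Omega\subset\RN$, where $N\ge2$ and $q>1$. Nothing else
is assumed about $\Omega$. We put $F=\RN\sms\Omega$ and $p=q'=q/(q-1)$, and write
$C$ for the Bessel capacity $C_{2,q'}$. The closure of a set $E$ in the $C$-fine
topology is $\widetilde E$, and $\partial_qE=\widetilde E\cap\widetilde{E^c}$.
The critical exponent is $q_c=N/(N-2)$, with $q_c=\infty$ if $N=2$. For $q<q_c$
points have positive capacity and $\widetilde E=\overline E$.

A solution $u$ \emph{blows up} at $y\in\partial\Omega$ if $u(x)\to\infty$ as
$\Omega\ni x\to y$. In the terminology of Marcus and V\'eron \cite{MV}, it is
\emph{large} if it blows up at every point of $\partial\Omega$, \emph{almost
large} if it does so at $C$-a.e.\ point of $\partial\Omega$, and
\emph{$\partial_q$-large} if it does so at $C$-a.e.\ point of $\partial_q\Omega$.
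Each of these classes contains the preceding one.

The existence question is settled. There is a maximal solution $U_F$ in
$\Omega$, and it is large when $q<q_c$. For $q\ge q_c$ it is large exactly when a
Wiener test involving $C$ holds on $\partial\Omega$. This is due to Dhersin and
Le Gall \cite{DL} for $q=2$ and to Labutin \cite{La} in general. In \cite{MV} it
is shown that $U_F$ is comparable to a capacitary potential $W_F$, that it is
always almost large, and that it is an increasing limit of solutions with measure
data carried by $F$.

For uniqueness, to our knowledge, only sufficient conditions have been available.
It holds in smooth domains \cite{LN,BM} and in domains that are locally graphs
\cite{MV97}. For $q<q_c$ it holds when
$\partial\Omega=\partial(\overline\Omega^{\,c})$ \cite{Ve}. For $q=2$ it holds
under a density condition on the Newtonian capacity of $F$ at every boundary
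point (see \cite{DL} and \cite[Ch.~VI]{LG}). For general $q\ge q_c$ the closest
results are those of Marcus and V\'eron. In \cite{MV07} the hypothesis is
\begin{equation}\label{old}
 C(F\sms\widetilde{F_0})=0,\qquad F_0=\text{the $C$-fine interior of $F$},
\end{equation}
and results III and III$'$ of \cite{MV} treat open and finely open sets that can
be approximated in capacity by open sets which nearly have this property. The
same paper points out that no necessary and sufficient condition is known, and
asks (Problem III) whether the $\partial_q$-large solution is unique in every
bounded open set. Later work such as \cite{CDG,Ki} goes in the direction of
general nonlinearities.

The answer involves classical potential theory as well as the capacity $C$. Let
$b(F)$ be the set of points at which $F$ is not thin for the Laplacian. It
consists of the interior of $F$ and of the points of $\partial\Omega$ that are
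regular for the Dirichlet problem. Put $F^\flat=\widetilde{b(F)}$ and consider
the condition
\begin{equation}\label{U}\tag{U}
 C(F\sms F^\flat)=0 .
\end{equation}
For $q\ge q_c$, by the definition of the fine topology, \eqref{U} says that
\[
 \sum_{m\ge0}\Big(2^{m(N-2q')}\,C\big(b(F)\cap B_{2^{-m}}(y)\big)\Big)^{q-1}=\infty
\]
at $C$-a.e.\ irregular point $y\in\partial\Omega$. For $q<q_c$ it says that
$F\cap B$ is non-polar for every ball $B$ centered on $\partial\Omega$. Our main
results are the following.

\medskip\noindent\textbf{I.} (Theorem \ref{t:uniq}) \emph{The almost large
solution in $\Omega$ is unique if and only if \eqref{U} holds. The same is true
of $\partial_q$-large solutions, and of large solutions whenever one exists. If
\eqref{U} fails, each of these classes that is not empty contains a continuum of
solutions.}

\smallskip
In particular, every open set that is regular for the Dirichlet problem has
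exactly one large solution, for every $q>1$. (Existence in this case is known,
see e.g.\ \cite{MV06}.) On the other hand, Problem III of \cite{MV} has a
negative answer, and for $q\ge q_c$ uniqueness can fail even if $F$ is the
closure of its interior.

\medskip\noindent\textbf{II.} (Theorems \ref{t:rep} and \ref{t:class})
\emph{The supersolutions $u:\RN\to[0,\infty]$ of \eqref{eq} are in one-to-one
correspondence $\tau\mapsto u_\tau$ with the traces $\tau=(S,\nu)$. The solutions
in $\Omega$ that blow up outside a polar subset of $\partial\Omega$ correspond to
the traces with $F^\flat\subset S\subset F$ and $\nu(\Omega)=0$.}

\smallskip
Here $S$ is a $C$-quasi closed set and $\nu$ is a measure on its complement (see
Definition \ref{d:trace}). Formally, $u_\tau$ solves $-\Delta u+u^q=\nu+\infty
\cdot\mathbf 1_S$. Which of these solutions are large is decided by the next
result, and for $q<q_c$ by Theorem \ref{t:sub}.

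\medskip\noindent\textbf{III.} (Theorem \ref{t:est}) \emph{If $q\ge q_c$ then
$c^{-1}W_\tau\le u_\tau\le cW_\tau$ at every point of $\RN$, where $c=c(N,q)$ and
$W_\tau$ is the Wiener series \eqref{W}.}

\smallskip
The case $\tau=(F,0)$ gives the estimate and the pointwise Wiener criterion of
\cite{MV}.

\medskip\noindent\textbf{I$'$.} (Theorem \ref{t:fine}) \emph{Condition \eqref{U}
implies uniqueness in every $C$-quasi open set, and in particular in every
$C$-finely open set. For bounded sets, and solutions in the sense of Definition
\ref{d:lim}, it is also necessary.}

\medskip
Result II is an interior counterpart of the classification of solutions in smooth
domains by their boundary trace, due to Mselati \cite{Ms}, Dynkin \cite{Dy} and
Marcus \cite{Ma}. Our traces are modelled on those of \cite{DK,MVtr}, and the idea
of detecting the singular set through the operator $-\Delta+u^{q-1}$ comes from
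\cite{DK,Ma}. The key observation here is that a suitable bounded solution $\zeta$
of $-\Delta\zeta+u^{q-1}\zeta=\psi$ belongs to $W^{2,q'}\loc$, however singular
$u$ may be. It can therefore be used as a test function, and $S=[\zeta=0]$. The
necessity of \eqref{U} comes from a nonlinear version of Evans' theorem on polar
sets. From \cite{MV} we use two results, stated in \eqref{MV1} and \eqref{MV2}.

\medskip
\hspace{1cm}\underline{Notation}
\begin{itemize}
\item A set is \emph{null} if its $C$ capacity is zero, and \emph{q.e.}\ means
outside a null set. $A\qsub B$ means that $A\sms B$ is null.
\item $A$ is \emph{quasi closed}, and $A^c$ is \emph{quasi open}, if there are
open sets $G$ of arbitrarily small $C$ capacity such that $A\sms G$ is closed.
\item \emph{Polar}, \emph{thin} and \emph{regular} always refer to the Laplacian.
\item $\G$ is the Bessel kernel of order two, so that $\G\mu=(1-\Delta)^{-1}\mu$.
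\item $\CT$ is the set of compactly supported $\phi\in W^{2,p}(\RN)$ with
$0\le\phi\le1$. Functions in $W^{2,p}\loc$ are taken Borel and $C$-quasi
continuous.
\item $[f>a]=\{x:f(x)>a\}$, $|E|$ is Lebesgue measure, and $0\cdot\infty=0$.
\end{itemize}

\section{Measure data and maximal solutions}\label{s:prel}
\subsection{Known results}
We use the normalization
$C(E)=\inf\{\|f\|_p^p:f\ge0,\ \G f\ge1\text{ on }E\}$. The following facts can be
found in \cite[Chapters 2 and 6]{AH}. The capacity $C$ is outer and countably
subadditive, Borel sets are capacitable, and for compact $K$
\begin{equation}\label{dual}
 C(K)^{1/p}=\sup\{\mu(K):\ \mu\ge0,\ \supp\mu\subset K,\ \|\G\mu\|_q\le1\}.
\end{equation}
For any $E$ the set $\widetilde E$ is quasi closed, and if $A$ is quasi closed
and $E\qsub A$ then $\widetilde E\qsub A$. Null sets are polar. From classical
potential theory \cite[Part 1, Ch.~XI]{Do} we recall that $b(E)$ is a $G_\delta$
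set, that it does not change when $E$ is modified by a polar set, and that
$E\sms b(E)$ is polar. Every non-polar Borel set contains a compact set carrying
a measure $\mu\ne0$ with $\G\mu$ continuous. All sets below are Borel up to a
null set.

Let $\M$ be the set of positive Radon measures on $\RN$ that vanish on null sets.
Let $\M(E)$ consist of those concentrated on $E$, and $\M_c$ of those with
compact support and $\G\mu\in L^q$. The latter act continuously on
$W^{2,p}\loc$. By Baras and Pierre \cite{BP} and Brezis \cite{Br}, for a positive
Radon measure $\mu$ the equation
\[
 -\Delta u+u^q=\mu\quad\text{in }\RN
\]
has a non-negative solution in $L^q\loc$ if and only if $\mu\in\M$. The solution
is unique and is denoted by $u_\mu$. Every $\mu\in\M$ is the limit of an
increasing sequence in $\M_c$ \cite{BP}.

The Keller--Osserman estimate for a closed set $A$ reads
\begin{equation}\label{KO}
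 U_A(x)\le c\,\dist(x,A)^{-2/(q-1)}.
\end{equation}
Hence $u_\mu\to0$ at infinity if $\mu$ has compact support. We use Kato's
inequality in the following form: if $z,f\in L^1\loc$ and $\alpha\ge0$ is a Radon
measure, then
\begin{equation}\label{Kato}
 \Delta z\ge f-\alpha\ \Longrightarrow\ \Delta z_+\ge f\mathbf 1_{[z>0]}-\alpha .
\end{equation}
By \cite{Br},
\begin{equation}\label{Liouville}
 0\le w\in L^q\loc(\RN),\quad \Delta w\ge w^q\ \Longrightarrow\ w=0 .
\end{equation}
Together these give the comparison principle: if $0\le u,v\in L^q\loc(\RN)$ and
$-\Delta u+u^q\le-\Delta v+v^q$ in $\RN$, then $u\le v$. By comparison and the
convexity of $t^q$, the map $\mu\mapsto u_\mu$ is increasing, concave and
subadditive, and $u_\mu\le\G\mu+1$ for $\mu\in\M_c$. Moreover
\begin{equation}\label{submod}
 u_{\alpha+\beta+\gamma}\le u_{\alpha+\beta}+u_{\beta+\gamma}-u_\beta
 \quad\text{a.e.}\qquad(\alpha,\beta,\gamma\in\M),
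\end{equation}
because $(a+a'-b)^q\ge a^q+a'^q-b^q$ whenever $a,a'\ge b\ge0$.

Testing the equation with $\phi^{2p}$, as in \cite{BP}, gives (see Appendix
\ref{a:test})
\begin{equation}\label{apriori}
 \Big|\int u_\mu^q\phi^{2p}dx-\int\phi^{2p}d\mu\Big|
 \le\frac12\int u_\mu^q\phi^{2p}dx+c\|\phi\|_{W^{2,p}}^p
\end{equation}
for all $\mu\in\M$ and $\phi\in\CT$.

\begin{lemma}\label{l:comp}
Let $\lambda_k\in\M$ and suppose that $u_{\lambda_k}\le g\in L^q\loc$ for all
$k$. There exist $\lambda\in\M$ and a subsequence along which, for every
$\beta\in\M$ and every $\phi\in\CT$,
\[
 u_{\lambda_k+\beta}\to u_{\lambda+\beta}\ \text{ in }L^q\loc,\qquad
 \int\phi\,d\lambda_k\to\int\phi\,d\lambda .
\]
\end{lemma}
\begin{proof}
By \eqref{apriori} a subsequence of $\lambda_k$ converges vaguely to a Radon
measure $\lambda$. The functions $u_{\lambda_k+\beta}$ are dominated by
$g+u_\beta$, and their Laplacians are locally bounded as measures. So they are
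relatively compact in $L^1\loc$, and hence in $L^q\loc$. Every limit solves the
equation with datum $\lambda+\beta$. Thus $\lambda\in\M$ and the limit is
$u_{\lambda+\beta}$. The last assertion follows from
$\int\phi\,d\lambda_k=\int(u_{\lambda_k}^q\phi-u_{\lambda_k}\Delta\phi)$.
\end{proof}
In particular $u_{\mu_j}\to u_\mu$ a.e.\ when $\mu_j\to\mu$ monotonically in $\M$.

\subsection{Supersolutions and the functions $V_E$}
Let $\CS$ be the class of measurable functions $u:\RN\to[0,\infty]$ such that
$w=\min(u,k)$ satisfies $-\Delta w+w^q\ge0$ in $\RN$ for every $k\in\mathbb N$.
These are the supersolutions of result II. The class $\CS$ is closed under
increasing limits, and it contains every $u_\mu$ by \eqref{Kato}. We always
normalize $u\in\CS$ by
\[
 u(y)=\operatorname*{ess\,lim\,inf}_{x\to y}u(x)\qquad\text{for every }y\in\RN .
\]
Then $\min(u,k)-k^q|x|^2/2N$ is superharmonic. Consequently $u$ is lower
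semicontinuous (l.s.c.) and is continuous in the classical fine topology, and if
$u_j\uparrow u$ a.e.\ in $\CS$ then $u_j\uparrow u$ everywhere. If $g$ is l.s.c.\
and $u\ge g$ a.e.\ in an open set, then $u\ge g$ at every point of that set. In
particular $\mu\mapsto u_\mu(y)$ is increasing and concave for every $y$.

As in \cite{MV} we put
\[
 V_E=\sup\{u_\mu:\mu\in\M(E)\}.
\]
By the Lindel\"of property, the supremum of $u_\mu$ over a family of measures
that is directed upward is the limit of $u_{\lambda_j}$ for an increasing
sequence $\lambda_j$ in the family. Such a supremum therefore belongs to $\CS$.
By \eqref{KO} it solves \eqref{eq} in any open set that the measures do not
charge. Clearly $V_{E\cup E'}\le V_E+V_{E'}$ a.e.

For $q\ge q_c$ and compact $K$ we quote Theorems 4.1 and 2.1 of \cite{MV}, the
second of which is due to Labutin \cite{La}:
\begin{gather}
 U_K=V_K\quad\text{in }K^c,\label{MV1}\\
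 U_K(0)\le c(N,q)\,C(K)\quad\text{if }K\subset[1/2\le|x|\le1].\label{MV2}
\end{gather}

\begin{proposition}\label{p:UV}
For all $N\ge2$, $q>1$ and every closed set $A$, $U_A=V_A$ in $A^c$.
\end{proposition}
\begin{proof}
Only $U_A\le V_A$ needs proof. Let $A$ be compact and non-empty. By \eqref{MV1}
we may assume that $q<q_c$, and we use the convexity argument of \cite{MV98}. By
scaling and rotation invariance, $V_{\{y\}}(x)=\ell|x-y|^{-2/(q-1)}$ with
$\ell>0$. With $d=\dist(\cdot,A)$, \eqref{KO} gives
$V_A\ge\ell d^{-2/(q-1)}\ge2\eps U_A$ for some $\eps>0$. Then
$w=(1+\eps)V_A-\eps U_A\ge V_A/2$, and $w$ is a supersolution in $A^c$ by
convexity. If $\mu\in\M(A)$ then $u_\mu\le\mu(A)\G(d)+1=o(w)$ as $d\to0$, so
$u_\mu\le w$ by the maximum principle. Hence $V_A\le w$, that is, $U_A\le V_A$.

For general $A$, the function $(U_A-U_{B_R^c})_+$, extended by zero outside
$B_R$, is a subsolution in the complement of $A\cap\overline B_R$. Therefore
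$U_A\le V_{A\cap\overline B_R}+U_{B_R^c}$ in $B_R\sms A$. Let $R\to\infty$ and
use \eqref{KO}.
\end{proof}

\begin{lemma}\label{l:V}
{\rm(i)} $V_E=\infty$ on $b(E)$. In particular $V_E=\infty$ a.e.\ in $E$.

{\rm(ii)} $\big|[V_E>\eps]\big|\le c(N,q,\eps)\,C(E)$ for every $\eps>0$.

{\rm(iii)} If $S_n$ are quasi closed sets decreasing to $S$, then
$V_{S_n}\downarrow V_S$ a.e.
\end{lemma}
\begin{proof}
(i) Suppose that $E\cap[V_E\le k]$ is not polar. It then contains a compact set
$K$ carrying a measure $\mu\neq0$ with $\G\mu$ continuous. For $t>0$ the function
$u_{t\mu}$ is bounded, hence continuous. It is subharmonic off $K$, at most $k$
on $K$, and tends to zero at infinity. So $u_{t\mu}\le k$ for all $t$, which
contradicts \eqref{apriori}. Thus $V_E=\infty$ on $E$ outside a polar set, and by
fine continuity on $b(E)$.

(ii) Let $G\supset E$ be open and let $\eta$ be the function of Lemma
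\ref{l:test}(i). Let $\mu\in\M(E)\cap\M_c$ and $\delta>0$. Then
$w=(u_\mu-\delta)_+$ has compact support and $-\Delta w+w^q\le\mu$. We test this
with $(1-\eta)^{2p}$, which vanishes $\mu$-a.e., and obtain from \eqref{young}
that $\int w^q(1-\eta)^{2p}\le c\|\eta\|_{W^{2,p}}^p$. Hence
$\int V_E^q(1-\eta)^{2p}\le c\,C(G)$. Since also $|[\eta>1/2]|\le c\,C(G)$, the
assertion follows.

(iii) Let $G$ be an open set of small capacity such that all the sets
$A_n=S_n\sms G$ are closed, and put $A=S\sms G$. In $A^c$ the functions $V_{A_n}$
decrease to a solution, which is at most $U_A=V_A\le V_S$. Since
$V_{S_n}\le V_{A_n}+V_G$, we get $\lim V_{S_n}\le V_S+V_G$ a.e.\ in $S^c$. By (i)
the same holds a.e.\ in $S$. Now let $C(G)\to0$ and apply (ii).
\end{proof}

\section{Representation of supersolutions}
\begin{definition}\label{d:trace}
A \emph{trace} is a pair $\tau=(S,\nu)$ such that

(a) $S$ is quasi closed, and $\nu$ is a positive Borel measure that vanishes on
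$S$ and on null sets;

(b) up to a null set, $S^c$ is a countable union of quasi open sets of finite
$\nu$ measure.

\noindent Two traces are identified if their measures coincide and their sets
differ by a null set. We put
\[
 \M_\tau=\{\mu\in\M:\ \mathbf 1_{S^c}\mu\le\nu\},\qquad
 u_\tau=\sup\{u_\mu:\mu\in\M_\tau\}.
\]
\end{definition}
The family $\M_\tau$ is directed upward, so $u_\tau\in\CS$. Note that
$u_{(S,0)}=V_S$.

\begin{theorem}\label{t:rep}
For every $u\in\CS$ there is exactly one trace $\tau$ such that $u=u_\tau$.
\end{theorem}

We need two lemmas. The first recovers $\tau$ from $u_\tau$.

\begin{lemma}\label{l:rec}
Let $\tau=(S,\nu)$ be a trace and let $\CT_\tau$ be the set of $\phi\in\CT$ such
that $\int u_\tau^q\phi^{2p}dx<\infty$.

{\rm(i)} A function $\phi\in\CT$ belongs to $\CT_\tau$ if and only if $\phi=0$
q.e.\ on $S$ and $\int\phi^{2p}d\nu<\infty$. In that case
\begin{equation}\label{recover}
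 \int\phi^{2p}d\nu=\int\big(u_\tau^q\phi^{2p}-u_\tau\Delta\phi^{2p}\big)dx .
\end{equation}

{\rm(ii)} There is a sequence $\phi_j\in\CT_\tau$ with
$S^c\qsub\bigcup_j[\phi_j>0]$.

{\rm(iii)} If $\mu\in\M$ and $u_{t\mu}\le u_\tau$ for all $t>0$, then
$\mu(S^c)=0$.
\end{lemma}
\begin{proof}
By \eqref{apriori}, $\phi\in\CT_\tau$ if and only if
$\sup_{\mu\in\M_\tau}\int\phi^{2p}d\mu<\infty$. If $S\cap[\phi>0]$ is not null,
it carries a non-zero measure of $\M$, all of whose multiples lie in $\M_\tau$,
and the supremum is infinite. Otherwise the supremum is $\int\phi^{2p}d\nu$. To
get \eqref{recover}, take an increasing sequence $\lambda_j\in\M_\tau$ with
$u_{\lambda_j}\uparrow u_\tau$ and $\mathbf 1_{S^c}\lambda_j\uparrow\nu$, and
pass to the limit in the equation for $u_{\lambda_j}$. This is legitimate because
$u_\tau\Delta\phi^{2p}\in L^1$ by \eqref{young}.

Part (ii) follows from (i) and Lemma \ref{l:test}(ii), applied to the sets in
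Definition \ref{d:trace}(b). In (iii), \eqref{apriori} shows that
$t\int\phi_j^{2p}d\mu$ is bounded in $t$. Hence $\mu([\phi_j>0])=0$ for all $j$.
\end{proof}

\begin{lemma}\label{l:dual}
Let $u\in\CS$, $u\not\equiv0$, and put $w_k=\min(u,k)$. There exist a bounded
function $\psi\ge0$, positive on $[u<\infty]$, and functions
$\zeta_k,\zeta\in W^{2,p}\loc$ with values in $[0,1]$, such that
\begin{gather}
 -\Delta\zeta_k+w_k^{q-1}\zeta_k=\psi\quad\text{in }\RN,\label{zetak}\\
 \zeta_k\rightharpoonup\zeta\ \text{ weakly in }W^{2,p}\loc,\qquad
 \int u^q\zeta^pdx<\infty .\label{zeta}
\end{gather}
\end{lemma}
\begin{proof}
Since $-\Delta w_1+w_1\ge0$, the strong maximum principle gives $w_1>0$. Put
$\psi=e^{-|x|}w_1^{q-1}/(1+u)$ and $L=\int e^{-|x|}dx$. Let $z=z_{k,R}$ solve
\eqref{zetak} in $B_R$ with zero boundary values. As $0\le\psi\le w_k^{q-1}$, we
have $0\le z\le1$. Also $z$ increases with $R$ and decreases with $k$.

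Let $\Phi:[0,1]\to[0,1]$ be smooth, convex and zero near $0$. Then
$\Phi(z)\in\CT$ and $\Delta\Phi(z)\ge\Phi'(z)\Delta z$. Since $w_k$ is a
supersolution,
\[
 0\le\int\big(w_k^q\Phi(z)-w_k\Delta\Phi(z)\big)
 \le\int_{B_R}\Big(w_k^q\Phi(z)-w_k\Phi'(z)\big(w_k^{q-1}z-\psi\big)\Big).
\]
Let $\Phi(t)\to t^p$ in $C^1[0,1]$. This gives
\[
 (p-1)\int_{B_R}w_k^qz^p\le p\int_{B_R}w_k\psi z^{p-1}\le pL .
\]
The function $\zeta_k=\lim_Rz_{k,R}$ solves \eqref{zetak}. Because $(q-1)p=q$,
\[
 \|w_k^{q-1}\zeta_k\|_p^p=\int w_k^q\zeta_k^p\le qL .
\]
So the decreasing sequence $\zeta_k$ is bounded in $W^{2,p}\loc$. Its limit
$\zeta$ satisfies $\int w_k^q\zeta^p\le qL$ for all $k$, and \eqref{zeta} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rep}]
\emph{Uniqueness.} Suppose that $u_\tau=u_{\tau'}$ with $\tau'=(S',\nu')$. Then
$\CT_\tau=\CT_{\tau'}$, so the functions $\phi_j$ of Lemma \ref{l:rec}(ii) vanish
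q.e.\ on $S'$. Hence $S'\qsub S$, and by symmetry $S\qsub S'$. Applying
\eqref{recover} to $\varphi\phi_j$ with smooth $\varphi\in\CT$, we find
$\phi_j^{2p}\nu=\phi_j^{2p}\nu'$ for all $j$. Thus $\nu=\nu'$.

\step{Construction of the trace}
If $u\equiv0$ take $\tau=(\emptyset,0)$. Otherwise we use the notation of Lemma
\ref{l:dual}. The measure $\mu_k=-\Delta w_k+w_k^q$ belongs to $\M$, and
$w_k=u_{\mu_k}$. Fix a smooth non-decreasing function $H$ with $H=0$ on
$(-\infty,1]$ and $H=1$ on $[2,\infty)$. Put
\[
 S=[\zeta=0],\qquad S_n=[\zeta\le2^{1-n}],\qquad\chi_n=H(2^n\zeta).
\]
These sets are quasi closed and $S_n\downarrow S$. Moreover
$\chi_n\uparrow\mathbf 1_{S^c}$, $\chi_{n+1}=1$ on $[\chi_n>0]$, and $\chi_n=1$
off $S_n$.

For all $k$ we have
\[
 u_{\chi_n\mu_k}\le g_n:=\min\big(u,V_{[\chi_n>0]}\big).
\]
We claim that $g_n\in L^q\loc$. On $[\chi_{n+1}>0]$ we have $\zeta>2^{-n-1}$, so
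$u^q$ is integrable there by \eqref{zeta}. On $[\chi_{n+1}=0]$ the function
$V_{[\chi_n>0]}^q$ is locally integrable, by \eqref{apriori} with
$\phi=\varphi(1-\chi_{n+1})$ and smooth $\varphi\in\CT$. This proves the claim.

By Lemma \ref{l:comp} and a diagonal argument there are measures $\nu_n\in\M$
such that, as $k\to\infty$ along one subsequence,
\begin{equation}\label{conv}
 u_{\chi_n\mu_k+\beta}\to u_{\nu_n+\beta}\ \text{ in }L^q\loc,\qquad
 \int\phi\chi_n\,d\mu_k\to\int\phi\,d\nu_n
\end{equation}
for all $n$, all $\beta\in\M$ and all $\phi\in\CT$. If $m>n$ then
$\chi_n\chi_m=\chi_n$, and the choice $\phi=\varphi\chi_n$ shows that
$\nu_n=\chi_n\nu_m$. Hence $\nu_m$ increases to a Borel measure $\nu$ with
$\nu_n=\chi_n\nu$. It vanishes on $S$ and on null sets, and it is finite on the
quasi open sets $B_n\sms S_n$. Thus $\tau=(S,\nu)$ is a trace.

\step{Proof that $u_\tau\le u$}
Let $\alpha\in\M_c\cap\M(S)$ and $\eps>0$, and put
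\[
 z_k=\big(u_{\chi_n\mu_k+\alpha}-w_k-\eps\big)_+ .
\]
By subadditivity $z_k\le(u_\alpha-\eps)_+$, so $z_k$ has compact support. We have
$\chi_n\mu_k\le\mu_k$, and $a^q-b^q\ge b^{q-1}(a-b)$ for $a\ge b\ge0$. Therefore
\eqref{Kato} gives
\[
 -\Delta z_k+w_k^{q-1}z_k\le\alpha .
\]
We test this with $\zeta_k$, cut off outside a neighborhood of $\supp z_k$. By
\eqref{zetak} and \eqref{zeta},
\[
 \int z_k\psi\,dx\le\int\zeta_k\,d\alpha\longrightarrow\int\zeta\,d\alpha=0 .
\]
Fatou's lemma and \eqref{conv} yield $\int(u_{\nu_n+\alpha}-u-\eps)_+\psi=0$.
Since $\psi>0$ on $[u<\infty]$, it follows that $u_{\nu_n+\alpha}\le u$. Every
$\mu\in\M_\tau$ is the increasing limit of measures
$\chi_n\mu+\alpha_n\le\nu_n+\alpha_n$ with $\alpha_n\in\M_c\cap\M(S)$. Hence
$u_\tau\le u$.

\step{Proof that $u\le u_\tau$}
Let $\beta\in\M(S)$. The measure $\beta+(1-\chi_n)\mu_k$ is concentrated on
$S_n$. So \eqref{submod} gives
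\[
 w_k\le u_{\mu_k+\beta}\le u_{\chi_n\mu_k+\beta}+V_{S_n}-u_\beta\quad\text{a.e.}
\]
Let $k\to\infty$. As $\nu_n+\beta\in\M_\tau$, we get
$u+u_\beta\le u_\tau+V_{S_n}$ a.e. Now let $u_\beta\uparrow V_S$, and then let
$n\to\infty$ using Lemma \ref{l:V}(iii). The result is
$u+V_S\le u_\tau+V_S$ a.e. Thus $u\le u_\tau$ a.e.\ on $[V_S<\infty]$. On the
remaining set $u_\tau\ge V_S=\infty$.
\end{proof}

\section{Pointwise estimates and a Wiener criterion}
Let $T=[1/2<|x|\le1]$ and $T_m=2^{-m}T$ for $m\in\mathbb Z$. For a trace
$\tau=(S,\nu)$ put
\[
 \Gamma(\tau)=\sup\{\lambda(T):\ \lambda\in\M_\tau\cap\M(T),\
 \|\G\lambda\|_q^q\le\lambda(T)\}.
\]
By \eqref{dual}, $\Gamma(\tau)\le C(T)$, and $\Gamma(\tau)=C(S\cap T)$ if $\nu=0$.
Measures and traces are rescaled by
\[
 \mu_{y,m}(E)=2^{m(N-2p)}\mu(y+2^{-m}E),\qquad
 \tau_{y,m}=\big(2^m(S-y),\nu_{y,m}\big),
\]
so that $u_\mu(y+2^{-m}x)=2^{2m/(q-1)}u_{\mu_{y,m}}(x)$. Define
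\begin{equation}\label{W}
 W_\tau(y)=\sum_{m\in\mathbb Z}2^{\frac{2m}{q-1}}\,\Gamma(\tau_{y,m}).
\end{equation}

\begin{theorem}\label{t:est}
Let $q\ge q_c$. There is a constant $c=c(N,q)$ such that, for every trace $\tau$,
\[
 c^{-1}W_\tau(y)\le u_\tau(y)\le c\,W_\tau(y)\qquad\text{for every }y\in\RN .
\]
In particular $u_\tau(x)\to\infty$ as $x\to y$ if and only if $W_\tau(y)=\infty$.
\end{theorem}
\begin{proof}
Here $N\ge3$. We take $y=0$ and write $I\mu$ for the Newtonian potential. If
$\mu\in\M_c$ then $u_\mu\le I\mu$ by comparison, and consequently
\begin{equation}\label{Green}
 I\mu-I\big[(I\mu)^q\big]\le u_\mu\le I\mu .
\end{equation}

\step{Upper estimate}
Since $\{0\}$ is null, each measure of $\M_\tau$ is an increasing limit of
measures of $\M_c$ carried by finitely many $T_m$. By subadditivity and scaling
it suffices to prove that $u_\mu(0)\le c\,\Gamma(\tau)$ for
$\mu\in\M_\tau\cap\M_c\cap\M(T)$.

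Let $\lambda$ maximize the concave functional
$\lambda(T)-\frac1q\|\G\lambda\|_q^q$ on the weakly compact set
$0\le\lambda\le\mu$, and put $f=(\G\lambda)^{q-1}$. The first variation gives
\[
 \G f\le1\quad\lambda\text{-a.e.},\qquad\G f\ge1\quad(\mu-\lambda)\text{-a.e.}
\]
Hence $\|f\|_p^p=\|\G\lambda\|_q^q=\int\G f\,d\lambda\le\lambda(T)$, and so
$\lambda(T)\le\Gamma(\tau)$. The measure $\mu-\lambda$ is concentrated on
$E=T\cap[\G f\ge1]$, and $C(E)\le\|f\|_p^p\le\Gamma(\tau)$. By \eqref{MV2},
\[
 u_\mu(0)\le I\lambda(0)+V_E(0)\le c\lambda(T)+c\,C(E)\le c\,\Gamma(\tau).
\]

\step{Lower estimate}
We follow the scheme of \cite[Section 3]{MV}. For finitely many $m$ choose
$\lambda_m\in\M_\tau\cap\M(T_m)$ such that $\lambda_m'=(\lambda_m)_{0,m}$
satisfies $\|\G\lambda'_m\|_q^q\le a_m:=\lambda_m'(T)$. Put
\[
 \lambda=\sum\lambda_m\in\M_\tau,\qquad
 b_m=\big(2^{\frac{2m}{q-1}}a_m\big)^{1/q},\qquad W=\sum b_m^q .
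\]
Then $I\lambda(0)\ge c_1W$. Let $\|\cdot\|_{(k)}$ be the norm of
$L^q(T_k;|x|^{2-N}dx)$. We claim that
\[
 \|I\lambda_m'\|_{(l)}\le c\,\gamma_l\,a_m^{1/q},\qquad
 \gamma_l=\begin{cases}2^{-2l/q},&l\ge0,\\ 2^{l(N-2-2/q)},&l<0.\end{cases}
\]
For $|l|\le2$ this holds because $I\lambda'_m\le c\,\G\lambda_m'$ on $T_l$. For
$|l|>2$ it follows from the bound $I\lambda_m'\le c\,a_m(1+|x|)^{2-N}$ on $T_l$,
together with $a_m\le C(T)$. As $q(N-2)>2$, the sequence $\gamma_l$ is summable.
Rescaling gives $\|I\lambda_m\|_{(k)}\le c\,\gamma_{k-m}b_m$. By Young's
convolution inequality,
\[
 I\big[(I\lambda)^q\big](0)=c\sum_k\|I\lambda\|_{(k)}^q
 \le c\sum_k\Big(\sum_m\gamma_{k-m}b_m\Big)^q\le c_2W .
\]
All the functions in \eqref{Green} are continuous near $0$ when $\mu=t\lambda$.
Hence $u_\tau(0)\ge u_{t\lambda}(0)\ge(c_1t-c_2t^q)W$ for $0<t\le1$. Fix a small
$t=t(N,q)$ and take the supremum over the choices of the $\lambda_m$.
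\end{proof}

In the subcritical range the blow-up set has a simpler description.

\begin{theorem}\label{t:sub}
Let $q<q_c$ and $\tau=(S,\nu)$. Then $u_\tau(y)=\infty$ if and only if either
$y\in S$ or $\int_{B_r(y)}\G(y-x)\,d\nu(x)=\infty$ for every $r>0$.
\end{theorem}

We use a lemma of a standard type (compare \cite{KV}), valid for all $q>1$. It
will be needed again in the next section.

\begin{lemma}\label{l:3G}
Let $\nu\in\M_c$ and suppose that $\G[(\G\nu)^{q-1}]$ is bounded. For every ball
$B$ there is $\delta>0$ such that $u_\nu\ge\delta\,\G\nu-2^q$ everywhere in $B$.
\end{lemma}
\begin{proof}
The kernel $\G$ is radially decreasing, and it is doubling on bounded sets. So
for $x\in B$, $y\in\supp\nu$ and all $z$,
\[
 \G(x-z)\,\G(z-y)\le c\,\G(x-y)\big(\G(x-z)+\G(z-y)\big).
\]
Integration against $(\G\nu)^{q-1}(z)\,dz\,d\nu(y)$ gives
$\G[(\G\nu)^q]\le A\,\G\nu$ in $B$ for some constant $A$. For $0<t\le1$ the
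function $w=u_{t\nu}$ satisfies $w\le t\G\nu+1$ and $w=t\G\nu+\G(w-w^q)$. Hence
$u_\nu\ge w\ge(t-2^qAt^q)\G\nu-2^q$ a.e.\ in $B$. Take $t$ small, and recall that
$\G\nu$ is l.s.c.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sub}]
In this range $S$ is closed and $\nu$ is locally finite in $S^c$. If $y\in S$
then $u_\tau\ge V_{\{y\}}$, which is infinite at $y$. If $y\notin S$, take a ball
$B\Subset S^c$ centered at $y$ and put $\nu'=\mathbf 1_B\nu$. Then
$u_{\nu'}\le u_\tau\le\G\nu'+1+V_{B^c}$ a.e., and $V_{B^c}$ is bounded near $y$.
Since $\G\in L^q$, H\"older's inequality shows that Lemma \ref{l:3G} applies to
$\nu'$. Thus $u_\tau(y)=\infty$ if and only if $\G\nu'(y)=\infty$.
\end{proof}

\section{Large solutions in open sets and uniqueness I}
In the two theorems of this section $\Omega$ is any non-empty open set and
$F=\Omega^c$. We call a trace $(S,\nu)$ \emph{admissible} if
\begin{equation}\label{adm}
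 F^\flat\qsub S\qsub F,\qquad\nu(F^c)=0 .
\end{equation}

\begin{theorem}\label{t:class}
The map $\tau\mapsto u_\tau|_\Omega$ is a bijection from the admissible traces
onto the solutions of \eqref{eq} in $\Omega$ that blow up outside a polar subset
of $\partial\Omega$. Every $\partial_q$-large solution is of this form. The
solution $u_\tau|_\Omega$ blows up at $y\in\partial\Omega$ if and only if
$u_\tau(y)=\infty$, and this is the case at every regular point.
\end{theorem}

For $q\ge q_c$ the large solutions are therefore exactly the functions
$u_\tau|_\Omega$ with $\tau$ admissible and $W_\tau=\infty$ at all irregular
boundary points. For $q<q_c$ they are identified in the same way by Theorem
\ref{t:sub}. If $F$ is polar, Theorem \ref{t:class} describes \emph{all}
non-negative solutions in $\Omega$.

\begin{theorem}\label{t:uniq}
The maximal solution $U_F$ is almost large.

{\rm(i)} If \eqref{U} holds, then $U_F$ is the only $\partial_q$-large solution
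in $\Omega$. It is also the only solution that blows up outside a polar subset of
$\partial\Omega$.

{\rm(ii)} If \eqref{U} fails, there is a continuum of solutions in $\Omega$, each
of which blows up at every boundary point at which $U_F$ does.
\end{theorem}

The first sentence is known from \cite{MV}, and our proof recovers it. Since
$U_F$ is large as soon as some large solution exists, the theorem contains result
I. The proofs depend on three lemmas. We state them in the generality required in
Section \ref{s:fine}.

\begin{lemma}\label{l:flat}
Let $F$ and $A$ be quasi closed sets and $F^\flat=\widetilde{b(F)}$. Then
$F\sms A$ is polar if and only if $F^\flat\qsub A$. In particular
$F^\flat\qsub F$, the set $F\sms F^\flat$ is polar, and $V_{F^\flat}=\infty$ on
$b(F)$.
\end{lemma}
\begin{proof}
If $F^\flat\qsub A$, then $F\sms A\subset(F\sms b(F))\cup(F^\flat\sms A)$ is
polar. Conversely, suppose that $F\sms A$ is polar. Given $\eps>0$, choose an
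open set $G$ with $A\sms G$ closed, and $f\ge0$ with $\G f\ge1$ on $G$ and
$\|f\|_p^p<\eps$. Up to a polar set $F$ is contained in $(A\sms G)\cup G$, so
$b(F)\subset(A\sms G)\cup b(G)$. The potential $\G f$ is superharmonic for
$1-\Delta$, hence continuous in the classical fine topology. Thus $\G f\ge1$ on
$b(G)$, and $C(b(F)\sms A)<\eps$. It follows that $b(F)\qsub A$, and then
$F^\flat\qsub A$.

For the remaining assertions take $A=F$ and $A=F^\flat$. The second choice gives
$b(F)\subset b(F^\flat)$, and Lemma \ref{l:V}(i) applies.
\end{proof}

\begin{lemma}\label{l:ext}
Let $D$ be quasi open, let $F=D^c$, and let $v\ge0$ be a function in $D$. Denote
by $\bar v$ its extension by $+\infty$ to $F$. Assume one of the following.

{\rm(a)} $D$ is open, and $v$ is a solution in $D$ that blows up outside a polar
subset $P$ of $\partial D$.

{\rm(b)} There are open sets $\Omega_n\supset D$ and solutions $v_n$ in
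$\Omega_n$ such that $v_n\to v$ a.e.\ in $D$, $C(\Omega_n\sms D)\to0$, and
$\lim_nC(Z_{n,k})=0$ for every $k$, where
\[
 Z_{n,k}=\Big\{y\in\partial_qD\cap\partial\Omega_n:\
 \liminf_{\Omega_n\ni x\to y}v_n(x)<k\Big\}.
\]
Then $\bar v=u_\tau$ a.e., for a trace $\tau=(S,\nu)$ with $F^\flat\qsub S$.
\end{lemma}
\begin{proof}
In case (a) put $\Omega_n=D$ and $v_n=v$. Fix $k$. We first find potentials
$s_n=\G\sigma_n$, with $\sigma_n\ge0$, such that $s_n\to0$ in $L^1\loc$ and
\begin{equation}\label{star}
 \liminf_{\Omega_n\ni x\to y}(v_n+s_n)(x)\ge k\qquad
 \text{for every }y\in F\cap\overline\Omega_n .
\end{equation}
In case (a) take $\sigma_n=\sigma/n$, where $\sigma$ is a finite measure with
$\G\sigma=\infty$ on $P$. In case (b) choose open sets
$G_n\supset(\Omega_n\sms D)\cup Z_{n,k}$ such that $C(G_n)\to0$ and
$\widetilde D\sms G_n$ is closed. Take $\sigma_n\to0$ in $L^p$ with $s_n\ge k$ on
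$G_n$, and let $y\in F\cap\overline\Omega_n$. If $y\notin\widetilde D\sms G_n$,
then all points of $\Omega_n$ near $y$ lie in $G_n$, because
$\Omega_n\sms G_n\subset\widetilde D\sms G_n$. If $y\in\widetilde D\sms G_n$,
then $y\in(\partial_qD\cap\partial\Omega_n)\sms Z_{n,k}$. In both cases
\eqref{star} holds.

Put $h_n=\min(k,v_n+s_n+1/n)$ in $\Omega_n$, and $h_n=k$ elsewhere. By
\eqref{star}, $h_n=k$ a.e.\ in an open neighborhood of $F$. In $\Omega_n$ we apply
\eqref{Kato} and use $\Delta s_n\le s_n$. Together these give
\[
 -\Delta h_n+h_n^q\ge-s_n\quad\text{in }\RN .
\]
Since $h_n\to\min(\bar v,k)$ boundedly and locally in measure, $\bar v\in\CS$. By
Theorem \ref{t:rep}, $\bar v=u_\tau$ a.e.\ for a trace $\tau=(S,\nu)$.

Now let $\mu$ be a measure with compact support in $F$ and $\G\mu$ bounded, and
take $k\ge\sup u_\mu$. The function $z_n=(u_\mu-h_n)_+$ vanishes a.e.\ near
$\supp\mu$. Hence $\Delta z_n\ge z_n^q-s_n$ in $\RN$, by \eqref{Kato}. Letting
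$n\to\infty$ and using \eqref{Liouville}, we obtain $u_\mu\le u_\tau$. This
applies to all multiples of $\mu$, so $\mu(S^c)=0$ by Lemma \ref{l:rec}(iii).
Therefore $F\sms S$ is polar, and $F^\flat\qsub S$ by Lemma \ref{l:flat}.
\end{proof}

Evans' theorem states that a compact polar set carries a measure whose potential
is infinite on the set. For \eqref{eq} the measure must also vanish on null sets,
and the blow-up must survive the absorption.

\begin{lemma}\label{l:Evans}
If $P$ is a polar $F_\sigma$ set, there is a finite measure $\mu\in\M(P)$ such
that $u_\mu=\infty$ q.e.\ on $P$.
\end{lemma}
\begin{proof}
By concavity $u_{t\mu}\ge tu_\mu$ for $0<t\le1$. We can therefore pass to
countable unions by summing measures with small weights, and it suffices to treat
a compact polar set $K$.

\step{Step 1: if $0\ne\nu\in\M_c\cap\M(K)$, then $\int u_\nu\,d\nu=\infty$}
The l.s.c.\ function $\G[(\G\nu)^{q-1}]$ has $\nu$-integral
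$\|\G\nu\|_q^q<\infty$. So it is bounded on a compact set of positive $\nu$
measure. Let $\nu'$ be the restriction of $\nu$ to this set. Then
$\G[(\G\nu')^{q-1}]$ is bounded on $\supp\nu'$, and hence on $\RN$ by the
boundedness principle for nonlinear potentials \cite[Section 2.6]{AH}. Lemma
\ref{l:3G} gives $u_\nu\ge u_{\nu'}\ge\delta\,\G\nu'-2^q$ on $K$. Finally
$\int\G\nu'\,d\nu'=\infty$, because a polar set carries no non-zero measure of
finite energy.

\step{Step 2: a minimax argument}
Let $\CB$ be the set of positive measures on $K$ with $\|\G\nu\|_q\le1$, and let
$\CB_j=\{\nu\in\CB:\nu(K)\ge1/j\}$. These sets are convex and weak$^*$ compact.
Put $L=4^jC(K)^{1/p}$. We claim that there is $\mu_j\in\CB$ with
\begin{equation}\label{minimax}
 \int u_{\mu_j}\,d\nu>L\qquad\text{for every }\nu\in\CB_j .
\end{equation}
We may assume that $\CB_j\ne\emptyset$. By Step 1 and lower semicontinuity, for
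each $\nu\in\CB_j$ there is a continuous function $g_\nu\le u_\nu$ on $K$ with
$\int g_\nu\,d\nu>L$. By compactness there are $\nu_1,\dots,\nu_n\in\CB_j$ such
that $\max_i\int g_{\nu_i}d\nu>L$ for all $\nu\in\CB_j$. So the image of $\CB_j$
under $\nu\mapsto(\int g_{\nu_i}d\nu)_{i\le n}$ is a compact convex set disjoint
from $(-\infty,L]^n$. A separating hyperplane provides $\theta_i\ge0$ with
$\sum\theta_i=1$ such that $\sum\theta_i\int g_{\nu_i}d\nu>L$ on $\CB_j$. By
concavity, $\mu_j=\sum\theta_i\nu_i$ satisfies \eqref{minimax}.

\step{Step 3}
The set $K_j=K\cap[u_{\mu_j}\le4^j]$ is compact. If $\nu\in\CB$ is supported in
$K_j$, then $\int u_{\mu_j}d\nu\le4^j\nu(K)\le L$ by \eqref{dual}, so
$\nu\notin\CB_j$. Hence $C(K_j)\le j^{-p}$. Put $\mu=\sum_{j\ge1}2^{-j}\mu_j\in\CB$.
Then $u_\mu\ge2^{-j}u_{\mu_j}>2^j$ on $K\sms K_j$. For every $k$ the set
$K\cap[u_\mu\le k]$ thus lies in $K_j$ for all large $j$, and so it is null.
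\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
Let $\tau$ be admissible. Then $u_\tau$ is a solution in $\Omega$, and
$u_\tau\ge V_{F^\flat}$. By Lemma \ref{l:flat}, $u_\tau=\infty$ on $b(F)$, and in
particular a.e.\ in $F$. This has two consequences. First, $u_\tau$ is determined
by its restriction to $\Omega$, so the map is injective by Theorem \ref{t:rep}.
Second, $u_\tau(y)=\liminf_{\Omega\ni x\to y}u_\tau(x)$ for $y\in\partial\Omega$.
This proves the last assertion of the theorem, and shows that $u_\tau$ blows up
outside the polar set $\partial\Omega\sms b(F)$.

Conversely, let $v$ blow up outside a polar set, or let it be $\partial_q$-large.
Lemma \ref{l:ext} applies, in the second case with $\Omega_n=\Omega$ and $v_n=v$.
So $v=u_\tau$ in $\Omega$, with $F^\flat\qsub S$. Every smooth $\phi\in\CT$
supported in $\Omega$ belongs to $\CT_\tau$, and the right hand side of
\eqref{recover} vanishes for it. By Lemma \ref{l:rec}(i), $S\cap\Omega$ is null
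and $\nu(\Omega)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniq}]
The set $P=F\sms b(F)$ is a polar $F_\sigma$. Let $\mu$ be given by Lemma
\ref{l:Evans}, so that $Z=P\cap[u_\mu<\infty]$ is null. Choose open sets
$G_j\supset Z$ with $C(G_j)\to0$, and put
\[
 v_j=\sup\big\{u_{\lambda+\mu/j}:\ \lambda\in\M\big(F^\flat\cup(F\cap G_j)\big)\big\}.
\]
This is a solution in $\Omega$, and there
\begin{equation}\label{sandwich}
 \max\big(V_{F^\flat},\,V_{F\cap G_j},\,u_\mu/j\big)\le v_j\le
 V_{F^\flat}+V_{F\cap G_j}+u_{\mu/j}.
\end{equation}
Hence $v_j$ blows up on $\partial\Omega\sms Z$. So does $U_F\ge v_j$, which is
therefore almost large.

Suppose that $U_F$ blows up at a point $y\in Z$, and let $B\subset G_j$ be an
open ball centered at $y$. By Proposition \ref{p:UV},
$U_F=V_F\le V_{F\cap G_j}+V_{F\sms B}$ in $\Omega$. The last term is bounded near
$y$ by \eqref{KO}. Thus \emph{$v_j$ blows up wherever $U_F$ does}. Moreover
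$v_j\to V_{F^\flat}$ locally in measure in $\Omega$, by \eqref{sandwich} and
Lemmas \ref{l:comp} and \ref{l:V}(ii).

(i) If \eqref{U} holds, the only admissible trace is $(F,0)$. The assertion
follows from Theorem \ref{t:class}.

(ii) If \eqref{U} fails, then $(F^\flat,0)$ and $(F,0)$ are different admissible
traces. So $V_{F^\flat}\ne U_F$ in $\Omega$, and $v_j\ne U_F$ for some $j$. Let
$(S,\nu)$ be the admissible trace of this $v_j$. It differs from $(F,0)$, so
$F\sms S$ is not null and carries a non-zero measure $\sigma\in\M_c$. The traces
$(S,\nu+t\sigma)$, $t\ge0$, are admissible and pairwise distinct. The
corresponding solutions are pairwise distinct, and all of them dominate $v_j$.
\end{proof}

\noindent\textit{Remark.} By \eqref{KO} the convergence $v_j\to V_{F^\flat}$ is
locally uniform in $\Omega$. So whenever large solutions exist, their infimum is
$V_{F^\flat}$ and their maximum is $V_F$.

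\begin{corollary}
{\rm(i)} If every point of $\partial\Omega$ is regular, then \eqref{eq} has
exactly one large solution in $\Omega$, for every $q>1$.

{\rm(ii)} If $q<q_c$, the large solution is unique if and only if $F\cap B$ is
non-polar for every ball $B$ centered on $\partial\Omega$.
\end{corollary}
\begin{proof}
In (i) we have $b(F)=F$. Hence \eqref{U} holds, and $U_F$ is large by Theorem
\ref{t:class}. In (ii) null sets are empty and $F^\flat=\overline{b(F)}$. An open
ball $B$ meets $b(F)$ exactly when $F\cap B$ is non-polar.
\end{proof}

\begin{example}
A ball from which a closed $(N-1)$-dimensional disc has been removed is regular,
so it has exactly one large solution. It does not satisfy \eqref{old}. Thus
conditions of that type are not necessary for any $q$, contrary to a remark on
the subcritical case in \cite[Appendix B]{MV}.
\end{example}

\begin{example}
Let $N\ge3$, $\Sigma=\{|x|=1,\ x_N=0\}$ and $\Omega=B_2\sms\Sigma$. The sphere
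$\Sigma$ is polar. The potential of its surface measure has a logarithmic
singularity, so $C(\Sigma)>0$ for every $q$. Thus $F^\flat=B_2^c$ and \eqref{U}
fails. The solution $U_\Sigma$ is almost large, and by symmetry it blows up on
all of $\Sigma$. Hence $U_F$ is large, and $\Omega$ has a continuum of large
solutions. This answers Problem III of \cite{MV} in the negative.
\end{example}

\begin{example}
Let $q\ge q_c$. Remove from the preceding domain a sequence of disjoint closed
balls $K_j$ that accumulate exactly on $\Sigma$ and satisfy $\sum C(K_j)<\infty$.
Now $F$ is the closure of its interior, and $U_F$ is still large. The set
$A=B_2^c\cup\bigcup K_j$ is quasi closed and $F\sms A=\Sigma$. By Lemma
\ref{l:flat}, \eqref{U} fails. So the condition of \cite{Ve}, which gives
uniqueness for $q<q_c$, does not give it for any $q\ge q_c$.
\end{example}

\section{Large solutions in finely open sets and uniqueness II}\label{s:fine}
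In this section $D$ is a quasi open set, for instance a $C$-finely open set, and
$F=D^c$. Conditions \eqref{U} and \eqref{adm} keep their meaning. Functions in
$D$ that agree a.e.\ are identified.

\begin{definition}\label{d:lim}
A function $v\ge0$ in $D$ is a \emph{$\partial_q$-large limit solution} if it
satisfies hypothesis (b) of Lemma \ref{l:ext}.
\end{definition}

This is the notion of \cite[Definitions 7.1 and 7.2]{MV}, with convergence a.e.\
in place of convergence in a family of weighted $L^q$ spaces. By passing to a
subsequence one sees that every $\partial_q$-large $C_{2,q'}$-strong solution in
the sense of \cite{MV} is a $\partial_q$-large limit solution.

\begin{theorem}\label{t:fine}
Every $\partial_q$-large limit solution in $D$ satisfies
$V_{F^\flat}\le v\le V_F<\infty$ a.e.\ in $D$. Hence there is at most one if
\eqref{U} holds. If $D$ is bounded, then $V_F$ is such a solution, and there is a
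continuum of them if \eqref{U} fails.
\end{theorem}
\begin{proof}
The lower bound follows from Lemma \ref{l:ext}. By Proposition \ref{p:UV},
$v_n\le V_{\Omega_n^c}\le V_F$ in $\Omega_n$, which gives the upper bound. By
Lemma \ref{l:rec}(ii), $V_F<\infty$ a.e.\ in $D$.

Assume now that $D$ is bounded. Choose increasing closed sets $F_n\subset F$ with
$C(F\sms F_n)\le2^{-n}$, and put $\Omega_n=F_n^c$. Let $\mu$ be the measure of
Lemma \ref{l:Evans} for $P=\bigcup_n(F_n\sms b(F))$. Consider any admissible
trace $\tau$ with $\mu\in\M_\tau$. Since $u_\tau\ge\max(V_{F^\flat},u_\mu)$, we
have $u_\tau=\infty$ q.e.\ on $F$. We show that $u_\tau|_D$ is a
$\partial_q$-large limit solution.

Take increasing $\lambda_n\in\M_\tau$ with $u_{\lambda_n}\uparrow u_\tau$, and
let $v_n$ be the solution with datum $\mathbf 1_{F_n}\lambda_n$. It solves
\eqref{eq} in $\Omega_n$, and $v_n\uparrow u_\tau$ everywhere. As $v_n$ is l.s.c.,
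\[
 Z_{n,k}\subset E_n:=\overline D\cap F\cap[v_n\le k].
\]
The sets $E_n$ decrease to a null set. Let $G$ be an open set of small capacity
that contains this null set and makes $F\sms G$ closed. The compact sets
$E_n\sms G$ have empty intersection, so $E_n\subset G$ for large $n$. Hence
$C(Z_{n,k})\to0$, as required.

This applies to $\tau=(F,0)$. If \eqref{U} fails, it also applies to the traces
$(F^\flat,\mathbf 1_{F\sms F^\flat}\mu+t\sigma)$, $t\ge0$, where
$0\ne\sigma\in\M_c\cap\M(F\sms F^\flat)$. The corresponding functions are
distinct by Theorem \ref{t:rep}. They are all infinite a.e.\ in $F$, so their
restrictions to $D$ are distinct.
\end{proof}

\appendix
\section{On the test functions}\label{a:test}
For $\phi\in W^{2,p}(\RN)$ with $0\le\phi\le1$, the Gagliardo--Nirenberg
inequality gives $\|\nabla\phi\|_{2p}^2\le c\|\phi\|_{W^{2,p}}$. Hence
$W^{2,p}\loc\cap L^\infty$ is closed under products and under composition with
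$C^2$ functions. We have
\[
 |\Delta\phi^{2p}|\le c\,\phi^{2p-2}\big(|\Delta\phi|+|\nabla\phi|^2\big),
 \qquad(2p-2)q=2p .
\]
So Young's inequality yields, for every measurable $w\ge0$,
\begin{equation}\label{young}
 \int w\,|\Delta\phi^{2p}|\,dx\le\frac12\int w^q\phi^{2p}dx+c\|\phi\|_{W^{2,p}}^p .
\end{equation}
The same inequality holds with $(1-\phi)^{2p}$ in place of $\phi^{2p}$ in both
integrals.

Suppose that $w\in L^q\loc$, $g\in L^1\loc$, $\mu\in\M$ and $-\Delta w+g\le\mu$.
Then
\[
 \int(g\phi-w\Delta\phi)\,dx\le\int\phi\,d\mu\qquad\text{for every }\phi\in\CT,
\]
with equality if $-\Delta w+g=\mu$. Indeed, the mollifications of $\phi$ are
uniformly bounded, converge in $W^{2,p}$, and converge q.e.\ along a subsequence.
Together with \eqref{young} this proves \eqref{apriori}.

\begin{lemma}\label{l:test}
{\rm(i)} If $G$ is open and $C(G)<\infty$, there is $\eta\in W^{2,p}(\RN)$ such
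that $0\le\eta\le1$, $\eta=1$ on $G$ and $\|\eta\|_{W^{2,p}}^p\le c\,C(G)$.

{\rm(ii)} If $Q$ is quasi open, there is a sequence $\phi_j\in\CT$, vanishing off
$Q$, such that $Q\qsub\bigcup_j[\phi_j>0]$.
\end{lemma}
\begin{proof}
Part (i) follows by smooth truncation of a nearly extremal potential
\cite[Section 3.3]{AH}. For (ii) (compare \cite[Appendix A]{MV}), take open sets
$G_i$ such that $Q\cup G_i$ is open and $C(G_i)\to0$, and let $\eta_i$ be given by
(i). We may assume that $\eta_i\to0$ q.e. Choose smooth $\varphi_{i,l}\in\CT$ with
$\bigcup_l[\varphi_{i,l}>0]=Q\cup G_i$. The functions $\varphi_{i,l}(1-\eta_i)$
have the required properties.
\end{proof}

\section{Open problems}
\noindent\textbf{Problem I.} Theorem \ref{t:class} covers the solutions that blow
up outside a polar part of the boundary. Is every non-negative solution in an
arbitrary bounded domain an increasing limit of solutions that have harmonic
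majorants? For $C^2$ domains the answer is affirmative \cite{Ms,Dy,Ma}.

\medskip
\noindent\textbf{Problem II.} Let $g$ be a convex increasing function that
satisfies the Keller--Osserman condition. Is the uniqueness of large solutions of
$-\Delta u+g(u)=0$ characterized by \eqref{U}, with $C_{2,q'}$ replaced by a
capacity adapted to $g$?

\begin{thebibliography}{99}
\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential
Theory}, Springer, 1996.
\bibitem{BM} C. Bandle and M. Marcus, \emph{``Large'' solutions of semilinear
elliptic equations: existence, uniqueness and asymptotic behaviour}, J. Anal.
Math. \textbf{58} (1992).
\bibitem{BP} P. Baras and M. Pierre, \emph{Singularit\'es \'eliminables pour des
\'equations semi-lin\'eaires}, Ann. Inst. Fourier \textbf{34} (1984).
\bibitem{Br} H. Brezis, \emph{Semilinear equations in $\RN$ without condition at
infinity}, Appl. Math. Optim. \textbf{12} (1984).
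\bibitem{CDG} O. Costin, L. Dupaigne and O. Goubet, \emph{Uniqueness of large
solutions}, J. Math. Anal. Appl. \textbf{395} (2012); arXiv:1202.2217.
\bibitem{DL} J.-S. Dhersin and J.-F. Le Gall, \emph{Wiener's test for
super-Brownian motion and the Brownian snake}, Probab. Theory Related Fields
\textbf{108} (1997).
\bibitem{Do} J.~L. Doob, \emph{Classical Potential Theory and Its Probabilistic
Counterpart}, Springer, 1984.
\bibitem{Dy} E.~B. Dynkin, \emph{Superdiffusions and Positive Solutions of
Nonlinear Partial Differential Equations}, Amer. Math. Soc., 2004.
\bibitem{DK} E.~B. Dynkin and S.~E. Kuznetsov, \emph{Fine topology and fine trace
on the boundary associated with a class of semilinear differential equations},
Comm. Pure Appl. Math. \textbf{51} (1998).
\bibitem{KV} N.~J. Kalton and I.~E. Verbitsky, \emph{Nonlinear equations and
weighted norm inequalities}, Trans. Amer. Math. Soc. \textbf{351} (1999).
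\bibitem{Ki} S. Kim, \emph{Boundary blow-up solutions: gradient asymptotics and
uniqueness}, arXiv:2608.17186.
\bibitem{La} D.~A. Labutin, \emph{Wiener regularity for large solutions of
nonlinear equations}, Ark. Mat. \textbf{41} (2003).
\bibitem{LG} J.-F. Le Gall, \emph{Spatial Branching Processes, Random Snakes and
Partial Differential Equations}, Birkh\"auser, 1999.
\bibitem{LN} C. Loewner and L. Nirenberg, \emph{Partial differential equations
invariant under conformal or projective transformations}, in: Contributions to
Analysis, Academic Press, 1974.
\bibitem{Ma} M. Marcus, \emph{Complete classification of the positive solutions
of $-\Delta u+u^q=0$}, J. Anal. Math. \textbf{117} (2012); arXiv:1009.3872.
\bibitem{MV97} M. Marcus and L. V\'eron, \emph{Uniqueness and asymptotic behavior
of solutions with boundary blow-up for a class of nonlinear elliptic equations},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{14} (1997), 237--274.
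\bibitem{MV98} M. Marcus and L. V\'eron, \emph{The boundary trace of positive
solutions of semilinear elliptic equations: the subcritical case}, Arch. Rational
Mech. Anal. \textbf{144} (1998).
\bibitem{MV06} M. Marcus and L. V\'eron, \emph{Maximal solutions of semilinear
elliptic equations with locally integrable forcing term}, Israel J. Math.
\textbf{152} (2006); arXiv:0805.2529.
\bibitem{MV07} M. Marcus and L. V\'eron, \emph{Maximal solutions of the equation
$\Delta u=u^q$ in arbitrary domains}, C. R. Acad. Sci. Paris, Ser. I \textbf{344}
(2007), 299--304.
\bibitem{MVtr} M. Marcus and L. V\'eron, \emph{The precise boundary trace of
positive solutions of the equation $\Delta u=u^q$ in the supercritical case},
Contemp. Math. \textbf{446} (2007); arXiv:math/0610102.
\bibitem{MV} M. Marcus and L. V\'eron, \emph{Maximal solutions for
$-\Delta u+u^q=0$ in open and finely open sets}, J. Math. Pures Appl. \textbf{91}
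(2009); arXiv:0810.1667.
\bibitem{Ms} B. Mselati, \emph{Classification and probabilistic representation of
the positive solutions of a semilinear elliptic equation}, Mem. Amer. Math. Soc.
\textbf{168} (2004).
\bibitem{Ve} L. V\'eron, \emph{Generalized boundary value problems for nonlinear
elliptic equations}, Electron. J. Differ. Equ. Conf. \textbf{6} (2001), 313--342.
\end{thebibliography}
\end{document}
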